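\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}

\title[An exact Brunn--Minkowski inequality]{Vector partition functions and an exact Brunn--Minkowski inequality for multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every vector partition function, and more generally the Hilbert function of every finitely generated multigraded complex domain, is log--concave on each coset of a sublattice of finite index. One can even make its $p$-th root concave on its support, for any prescribed $p$ larger than its degree of growth. The inequality has no error term, and it holds across the walls and up to the boundary of the cone.
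\smallskip

It follows that Okounkov's log--concavity conjecture for Littlewood--Richardson coefficients, which is false as stated, becomes true after stretching by a factor depending only on the group. The same holds for all branching multiplicities of reductive groups, in particular for Kronecker and plethysm coefficients.
\end{abstract}
\maketitle

\section{Introduction}

Let us fix the objects. We are given a lattice $\Gamma$ in a real vector space $V$ and a finitely generated commutative domain $R=\bigoplus_{\gamma\in\Gamma}R_\gamma$ over $\C$, with $R_0=\C$. Let $X=[a_1,\dots,a_m]$ list the degrees of a system of homogeneous generators. We study the {\it Hilbert function}
$$h(\gamma):=\dim R_\gamma .$$
When $R$ is a polynomial ring, $h$ is the {\it vector partition function} $\mathcal P_X$. Other choices of $R$ give the number of integral points in a polytope with moving facets, and the weight, tensor product and branching multiplicities of reductive groups.

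Two general facts are known about such functions. The first is exact, but requires a sublattice. By results of Dahmen--Micchelli \cite{DM} and Szenes--Vergne \cite{SV}, $\mathcal P_X$ is piecewise polynomial on each coset of a sublattice of finite index. De Concini, Procesi and Vergne \cite{DPV} derive this, together with the wall crossing formulae, from a localization formula. Through free resolutions the property passes to Hilbert functions.

The second fact is asymptotic. The leading term of $h$ has degree
$$n:=\dim R-\dim\langle X\rangle,$$
where $\dim R$ is the Krull dimension and $\langle X\rangle$ is the span of $X$, and the $n$-th root of this term is concave on the cone $C(X)$ generated by $X$. For $\mathcal P_X$ this is the Brunn--Minkowski inequality. For multiplicities it is due to Okounkov \cite{O1}; see \cite{Gra} for Duistermaat--Heckman measures and \cite{LM}, \cite{KK} for graded algebras.

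Okounkov then asked why multiplicities themselves should be log--concave, and conjectured that the Littlewood--Richardson coefficients are \cite{O2}. Chindris, Derksen and Weyman \cite{CDW} found counterexamples. Exact inequalities have been obtained in special situations, such as root directions in type $A$ \cite{HMMS}, \cite{KMS}. Barvinok \cite{Ba} proved an inequality with a correction factor for integer flows, and totally unimodular systems are the subject of the recent work \cite{LY}.

We show here that concavity has the same status as polynomiality: it holds exactly, for every $R$, on the cosets of a sublattice. For each real $p>n$ there is an integer $N\geq1$ such that
\begin{equation}\label{intro}
h(\gamma)^{1/p}\ \geq\ \sum_j\lambda_j\,h(\gamma_j)^{1/p}
\end{equation}
whenever $\gamma=\sum_j\lambda_j\gamma_j$ is a convex combination, $h(\gamma_j)\neq0$, and the points $\gamma,\gamma_j$ lie in one coset of $N\Gamma$ (Theorem \ref{main}). In particular $h$ is log--concave on each coset. Already for partition functions one cannot take $N=1$ or $p=n$. In Section \ref{mult} we deduce the stretched form of Okounkov's conjecture for all branching problems, and inclusions such as $V_{\lambda+N\mu}\otimes V_{\lambda-N\mu}\subset V_\lambda\otimes V_\lambda$ for every connected reductive group. Our proof does not give an explicit value of $N$.

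Inequality (\ref{intro}) is not a formal consequence of its asymptotic version. For three points $\gamma-k,\gamma,\gamma+k$, with $k$ fixed and $\gamma$ large, the gain provided by the leading term is typically of relative size $|\gamma|^{-2}$, and it may be much smaller or zero. The lower terms have relative size $|\gamma|^{-1}$ and change from one chamber to the next. The point is that their variation is always controlled by the gain itself. We obtain this from a restriction inequality for the quadratic forms given by the Hodge index theorem (Proposition \ref{restr}). The use of that theorem to prove inequalities of Brunn--Minkowski type goes back to Khovanskii and Teissier.

\section{Special quadratic forms}

\subsection{Notations and classical facts}
In this section a {\it variety} is a reduced and irreducible complex projective variety. Line bundles are written additively, and $\mathcal H(L)$ means $\mathcal H\otimes L$. A {\it class} is a real linear combination of line bundles modulo numerical equivalence. We use three classical facts.

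\begin{enumerate}[(A)]
\item Let $Y$ be a variety of dimension $j$ and let $L_1,\dots,L_j$ be nef classes. Then $Y\cdot L_1\cdots L_j\geq0$. If $j\geq2$, the form $(\xi,\zeta):=Y\cdot\xi\zeta L_1\cdots L_{j-2}$ has at most one positive eigenvalue. Thus $(\xi,\xi)(L,L)\leq(\xi,L)^2$ whenever $(L,L)>0$. This is the Hodge index theorem, reduced to surfaces as in \cite[\S1.6]{La}.

\item Let $\mathcal H$ be a coherent sheaf on a variety $Z$. There are finitely many subvarieties $Y$ of its support and rational numbers $c_Y$ such that, for every line bundle $L$,
$$\chi(Z,\mathcal H(L))=\sum_Yc_Y\;Y\cdot L^{\dim Y}.$$
Moreover $c_Z=\operatorname{rank}\mathcal H/(\dim Z)!$. This is the Riemann--Roch theorem for singular varieties \cite[\S18.3]{Fu}.

\item Let $Z\subset\prod_{i\in I}\mathbb P^{n_i}$ be a subvariety, with hyperplane bundles $L_i$. Every coherent sheaf $\mathcal H$ on $Z$ is associated to a finitely generated $\Z^I$--graded module $H$ over the multihomogeneous coordinate ring. For any such $H$, when all the $t_i$ are large, $\mathcal H(\sum t_iL_i)$ has no higher cohomology and its space of sections is $H_t$. This is Serre's theorem; it follows from a finite free resolution and the K\"unneth formula.
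\end{enumerate}

\subsection{The forms $Q_Y$}
Let $Y$ be a variety of dimension $j$ and $L$ a nef class such that $v_Y:=Y\cdot L^j$ is positive.

\begin{definition}
For a class $\xi$ we set
$$S_Y(\xi):=\frac{(Y\cdot\xi L^{j-1})^2}{v_Y},\qquad H_Y(\xi):=S_Y(\xi)-Y\cdot\xi^2L^{j-2},$$
and $Q_Y:=S_Y+H_Y$. An intersection number containing a negative power of $L$ is read as $0$.
\end{definition}

The form $S_Y$ is positive semidefinite, and by (A) so is $H_Y$. The intersection form is their difference. Applying the Cauchy--Schwarz inequality to each of them, we get
\begin{equation}\label{cs}
(Y\cdot\xi\zeta L^{j-2})^2\leq Q_Y(\xi)\,Q_Y(\zeta).
\end{equation}
The form $Q_Y$ is comparable with the Hessian of $-\log v_Y$, which defines the usual metric on the ample cone (cf. \cite{Wi}).

Now fix a variety $Z$ with a very ample line bundle $A$. Assume that
$$\rho\geq1\quad\text{and}\quad L-\rho A\ \text{ is nef}.$$
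Then $L$ is ample, so $Q_Y$ is defined for all subvarieties $Y$ of $Z$. The letter $C$ denotes positive constants, changing from line to line. They may depend on $Z$, on $A$ and on the subvarieties considered, but not on $L$, $\rho$ or $\xi$.

\begin{lemma}\label{vol}
If $W\subsetneq Y$ are subvarieties of $Z$, then $v_W\leq C\rho^{-1}v_Y$.
\end{lemma}
\begin{proof}
Joining $W$ to $Y$ by a chain of subvarieties, we may assume that $W$ has codimension one in $Y$. For some integer $c\geq1$ there is a non zero section of $cA$ on $Y$ which vanishes on $W$. Write its cycle of zeros as
\begin{equation}\label{zeros}
\sum_lm_lW_l,\qquad W_1=W,\quad m_l\geq1 .
\end{equation}
With $j=\dim Y$, we get $v_W\leq c\,Y\cdot AL^{j-1}\leq c\rho^{-1}v_Y$.
\end{proof}

The same estimate holds for the quadratic forms. It is uniform in $L$, although the eigenvalues of $Q_Y$ may have very different orders of magnitude.

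\begin{proposition}\label{restr}
If $W\subsetneq Y$ are subvarieties of $Z$, then for every class $\xi$ on $Z$
$$Q_W(\xi)\leq C\rho^{-1}Q_Y(\xi).$$
\end{proposition}
\begin{proof}
Again we may assume that $W$ has codimension one. Let $j=\dim Y$. If $j=1$ then $Q_W=0$, so let $j\geq2$.

We first bound $S_W$. Let $\pi:\tilde Y\to Y$ be the blow--up of the ideal of $W$, and let $E=\pi^{-1}(W)$, an effective Cartier divisor. We pull back $L$ and $\xi$ to $\tilde Y$, so that $v_{\tilde Y}=v_Y$ and $Q_{\tilde Y}(\xi)=Q_Y(\xi)$. We have $\pi_*[E]=\mu[W]$ with $\mu\geq1$. The push--forward of $E\cdot[E]$ is represented by a fixed cycle of dimension $j-2$ on $W$. By the projection formula and Lemma \ref{vol},
$$|\tilde Y\cdot E^2L^{j-2}|\leq C\rho^{-1}v_W,\qquad S_{\tilde Y}(E)=\frac{\mu^2v_W^2}{v_Y}\leq C\rho^{-1}v_W .$$
Hence $Q_{\tilde Y}(E)\leq C\rho^{-1}v_W$. Formula (\ref{cs}) on $\tilde Y$ gives
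$$\mu^2(W\cdot\xi L^{j-2})^2=(\tilde Y\cdot E\xi L^{j-2})^2\leq C\rho^{-1}v_W\,Q_Y(\xi),$$
and therefore
\begin{equation}\label{sw}
S_W(\xi)\leq C\rho^{-1}Q_Y(\xi).
\end{equation}
If $j=2$ then $Q_W=2S_W$ and we are done.

Let $j\geq3$. The class $P:=L-\frac\rho2A$ is ample and $0<Y\cdot PL^{j-1}\leq v_Y$. It follows that $Q_Y(P)\leq2S_Y(P)\leq2\,Y\cdot PL^{j-1}$. Apply (A) to the form $Y\cdot\xi\zeta PL^{j-3}$, and then (\ref{cs}):
$$Y\cdot\xi^2PL^{j-3}\leq\frac{(Y\cdot\xi PL^{j-2})^2}{Y\cdot PL^{j-1}}\leq2Q_Y(\xi).$$
Thus
$$-\tfrac\rho2\,Y\cdot A\xi^2L^{j-3}=Y\cdot\xi^2PL^{j-3}-Y\cdot\xi^2L^{j-2}\leq3Q_Y(\xi).$$
Now use the cycle (\ref{zeros}). Each $H_{W_l}(\xi)$ is non negative and (\ref{sw}) holds for each $W_l$, so
$$H_W(\xi)\leq\sum_lm_lH_{W_l}(\xi)=\sum_lm_lS_{W_l}(\xi)-c\,Y\cdot A\xi^2L^{j-3}\leq C\rho^{-1}Q_Y(\xi).$$
Together with (\ref{sw}) this proves the proposition.
\end{proof}

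\subsection{An inequality for sections}
Let $Z\subset\prod_{i\in I}\mathbb P^{n_i}$ be a subvariety of dimension $e$, with hyperplane bundles $L_i$. Split $I$ into two parts $I^+,I^-$, possibly empty. For $t\in\N^I$ put
$$D^\pm:=\sum_{i\in I^\pm}t_iL_i .$$

\begin{theorem}\label{sections}
Let $\mathcal G$ be a coherent sheaf of positive rank on $Z$, and let $p>e$. There is $\rho_0$ such that, whenever $t_i\geq\rho_0$ for all $i$,
$$h^0(\mathcal G(2D^+))^{1/p}+h^0(\mathcal G(2D^-))^{1/p}\leq2\,h^0(\mathcal G(D^++D^-))^{1/p}.$$
\end{theorem}

Notice that the ratios $t_i/t_{i'}$ are not assumed to be bounded, and that $D^+$ and $D^-$ need not be ample.

\begin{proof}
If $e=0$ the three dimensions are equal. So let $e\geq1$; then $p>1$. Put $A:=\sum_iL_i$ and $\rho:=\min_it_i$, which we take large. All constants, including those implied by the symbol $O$, are independent of $t$. For $\theta\in[-1,1]$ and a subvariety $Y$ of $Z$ set
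$$\kappa:=D^+-D^-,\qquad D(\theta):=D^++D^-+\theta\kappa,\qquad g_Y(\theta):=Y\cdot D(\theta)^{\dim Y}.$$
For $|\theta|<1$, denote by $S_Y^\theta,H_Y^\theta,Q_Y^\theta$ the values at $\kappa$ of our three forms, computed with $L=D(\theta)$. Finally set
$$v:=g_Z(0),\qquad\eta:=\frac1v\int_{-1/2}^{1/2}Q_Z^\theta\,d\theta .$$
The numbers $Y\cdot(D^+)^l(D^-)^{\dim Y-l}$ lie between $0$ and $g_Y(0)$. Expanding $D(\theta)=(1+\theta)D^++(1-\theta)D^-$, we see that $0\leq g_Y\leq2^eg_Y(0)$ on $[-1,1]$, that $g_Y\geq2^{-e}g_Y(0)$ on $[-\frac12,\frac12]$, and that $0\leq\eta\leq C$.
\smallskip

{\it i) The leading term.} Let $w:=(g_Z/v)^{1/p}$. Since $(g_Z')^2=e^2g_ZS_Z^\theta$ and $g_Z''=e(e-1)(S_Z^\theta-H_Z^\theta)$, we find, for $|\theta|<1$,
$$-w''=\frac{e\,w}{p\,g_Z}\Big(\big(1-\frac ep\big)S_Z^\theta+(e-1)H_Z^\theta\Big).$$
As $p>e$, the last factor is at least a positive constant times $Q_Z^\theta$; for $e=1$, recall that $Q_Z=2S_Z$. Put
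$$y_\pm:=\frac{g_Z(\pm1)}v-1,\qquad\Phi(y_+,y_-):=2-(1+y_+)^{1/p}-(1+y_-)^{1/p}.$$
We obtain, with a constant $c_0>0$,
\begin{equation}\label{gain}
\Phi(y_+,y_-)=\int_{-1}^1(1-|\theta|)(-w''(\theta))\,d\theta\geq c_0\eta .
\end{equation}

{\it ii) The lower terms.} Put $\epsilon_Y:=\rho^{-1}$ if $Y\neq Z$, and $\epsilon_Z:=1$. For $|\theta|\leq\frac12$ the class $D(\theta)-\frac\rho2A$ is nef. So Lemma \ref{vol} gives $g_Y(0)\leq C\epsilon_Yv$, and Proposition \ref{restr} gives
$$\int_{-1/2}^{1/2}Q_Y^\theta\,d\theta\leq C\epsilon_Yv\eta .$$
On the other hand $(g_Y')^2\leq e^2g_YQ_Y^\theta$ and $|g_Y''|\leq e^2Q_Y^\theta$. This bounds the $L^2$ norm of $g_Y'$ and the $L^1$ norm of $g_Y''$ on $[-\frac12,\frac12]$. All norms on polynomials of degree at most $e$ are equivalent, so on the whole of $[-1,1]$ we have
\begin{equation}\label{der}
(g_Y')^2\leq C\epsilon_Y\,g_Y(0)\,v\eta,\qquad|g_Y''|\leq C\epsilon_Yv\eta .
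\end{equation}
In particular
\begin{equation}\label{diff}
\begin{split}
g_Y(\pm1)-g_Y(0)&=O(\epsilon_Yv\sqrt\eta),\\
g_Y(1)+g_Y(-1)-2g_Y(0)&=O(\epsilon_Yv\eta).
\end{split}
\end{equation}

{\it iii) The end points.} We claim that, for $\theta=-1,0,1$,
\begin{equation}\label{ends}
h^0(\mathcal G(D(\theta)))=\chi(Z,\mathcal G(D(\theta)))+O(v\eta/\rho).
\end{equation}
For $\theta=0$ there is no error, by (C). By symmetry it remains to treat $\theta=1$. Let $\pi:Z\to Z^+$ be the projection onto the image of $Z$ in $\prod_{i\in I^+}\mathbb P^{n_i}$. The bundle $D(1)=2D^+$ comes from $Z^+$, and
$$\chi(Z,\mathcal G(2D^+))=\sum_{l\geq0}(-1)^l\chi\big(Z^+,(R^l\pi_*\mathcal G)(2D^+)\big).$$
By (C) on $Z^+$, the term $l=0$ equals $h^0(\mathcal G(2D^+))$. For $l>0$, the sheaf $R^l\pi_*\mathcal G$ is supported on the closed set over which the fibers of $\pi$ have positive dimension. By (B) it is enough to show that
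$$W\cdot(2D^+)^{\dim W}\leq Cv\eta/\rho$$
for each subvariety $W$ of this closed set.

Choose a component $Y$ of $\pi^{-1}(W)$ with $\pi(Y)=W$ and $\dim Y>\dim W$. Then $g_Y(1)=0$. The mean value theorem and (\ref{der}) give $g_Y(0)^2\leq Cg_Y(0)v\eta$, that is $g_Y(0)\leq Cv\eta$. Next choose a subvariety $W'\subsetneq Y$ which maps onto $W$ and has the same dimension as $W$. By the projection formula and Lemma \ref{vol},
$$W\cdot(2D^+)^{\dim W}\leq g_{W'}(1)\leq2^eg_{W'}(0)\leq C\rho^{-1}g_Y(0)\leq Cv\eta/\rho .$$
This proves (\ref{ends}).
\smallskip

{\it iv) Comparison.} By (B) and (\ref{ends}), for $\theta=-1,0,1$,
$$h^0(\mathcal G(D(\theta)))=c_Zg_Z(\theta)+\sum_{Y\neq Z}c_Yg_Y(\theta)+O(v\eta/\rho).$$
Here $c_Z>0$, and the $Y$ and $c_Y$ do not depend on $t$. For $\theta=0$ the value is $c_Zv(1+O(1/\rho))$. Put
$$z_\pm:=\frac{h^0(\mathcal G(2D^\pm))}{h^0(\mathcal G(D^++D^-))}-1 .$$
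We must show that $\Phi(z_+,z_-)\geq0$. From (\ref{diff}) we get
\begin{align*}
y_\pm&=O(\sqrt\eta),&y_++y_-&=O(\eta),\\
z_\pm-y_\pm&=O(\sqrt\eta/\rho),&z_++z_--y_+-y_-&=O(\eta/\rho).
\end{align*}
Fix a constant $\eta_0>0$ such that $\eta\leq\eta_0$ implies $|y_\pm|,|z_\pm|\leq\frac12$.

Suppose that $\eta\leq\eta_0$. On $[-\frac12,\frac12]$ we can write $(1+y)^{1/p}=1+y/p+\phi(y)$ with $|\phi'(y)|\leq C|y|$. Then $\phi(z_\pm)-\phi(y_\pm)=O(\eta/\rho)$, and by (\ref{gain})
$$\Phi(z_+,z_-)=\Phi(y_+,y_-)+O(\eta/\rho)\geq(c_0-C/\rho)\,\eta .$$
Suppose that $\eta>\eta_0$. Since $|a^{1/p}-b^{1/p}|\leq|a-b|^{1/p}$ for $a,b\geq0$, we have $\Phi(z_+,z_-)\geq c_0\eta_0-C\rho^{-1/p}$. In both cases $\Phi(z_+,z_-)\geq0$ as soon as $\rho$ exceeds a constant.
\end{proof}

\section{A concavity property}

\subsection{The function $h_M$}\label{setting}
Let $R$ and $n$ be as in the introduction. We choose non zero homogeneous generators $x_1,\dots,x_m$ of $R$, with non zero degrees $X=[a_1,\dots,a_m]$. It costs nothing to treat modules, so let $M$ be a finitely generated, graded, {\it torsion free} $R$--module. Set
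$$h_M(\gamma):=\dim M_\gamma,\qquad\Sigma:=\{\gamma\in\Gamma\,|\,M_\gamma\neq0\}.$$
If $b_1,\dots,b_s$ are the degrees of non zero homogeneous generators of $M$, the absence of torsion gives
\begin{equation}\label{supp}
\Sigma=\bigcup_{l=1}^s(b_l+\N X).
\end{equation}

All statements of this section concern points of $\Sigma$ lying in one coset of $N\Gamma$, and they remain true when $N$ is replaced by a multiple. In proving them we may assume that $X$ spans $V$. Indeed, let $\Gamma':=\Gamma\cap\langle X\rangle$. The module $M$ is a finite direct sum of shifts of $\Gamma'$--graded modules, one for each coset of $\Gamma'$ meeting $\Sigma$. Since $\Gamma/\Gamma'$ is free, these cosets stay distinct modulo $N\Gamma$ for large $N$, and $N\Gamma\cap\Gamma'=N\Gamma'$. So from now on $X$ spans $V$, and we leave aside the trivial case in which $d:=\dim V$ is zero.

We borrow two notions from \cite{DPV}. The hyperplanes spanned by elements of $X$ cut $V$ into open cones, called {\it topes}. We write $\Gamma_X$ for the lattice of vectors having integral coordinates in every basis of $V$ contained in $X$. The cone $C(X)$ is the union of the closures of the topes which it contains. Each of these closures is generated, as a cone, by finitely many elements of $\Gamma_X$.

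We shall use Gordan's lemma in the following form. If the recession cone of a polyhedron is generated by integral vectors $w_1,\dots,w_q$, then the integral points of the polyhedron form finitely many translates of $\sum_i\N w_i$. To see this, write the polyhedron as a polytope plus its recession cone, and take integral parts of the coefficients of the $w_i$.

\subsection{Some properties of topes}

\begin{lemma}\label{fg}
Let $\tau\subset C(X)$ be a tope, let $\alpha_1,\dots,\alpha_r\in\overline\tau\cap\Gamma_X$ and let $b\in\Gamma$. Then each $R_{\alpha_i}$ is non zero, and
$$\bigoplus_{t\in\N^r}M_{b+\sum t_i\alpha_i}\quad\text{is finitely generated over}\quad\bigoplus_{t\in\N^r}R_{\alpha_1}^{t_1}\cdots R_{\alpha_r}^{t_r}.$$
\end{lemma}
For $r=0$ this says that $h_M(b)$ is finite.
\begin{proof}
Each $\alpha_i$ has non negative coordinates in some basis contained in $X$, and these are integers. So $R_{\alpha_i}$ contains a monomial in the generators, which is non zero since $R$ is a domain.

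For $u\in\R^m$ write $Xu:=\sum_lu_la_l$. We claim that the cone
$$K:=\Big\{(u,t)\in\R_{\geq0}^m\times\R_{\geq0}^r\ \Big|\ Xu=\sum_it_i\alpha_i\Big\}$$
is generated by finitely many integral points $(u,t)$ in which $t$ is either $0$ or a coordinate vector.

Fix $t\geq0$ and put $\gamma:=\sum t_i\alpha_i$. The polyhedron $\{u\geq0\,|\,Xu=\gamma\}$ is the sum of the convex hull of its vertices and of the rational cone $\{u\geq0\,|\,Xu=0\}$. A vertex $u$ is the vector of coordinates of $\gamma$ in some basis contained in $X$, extended by zero. Let $u^{(i)}\in\Z^m$ be the vector of coordinates of $\alpha_i$ in the same basis, so that $u=\sum t_iu^{(i)}$. The kernel of a coordinate function is spanned by elements of $X$, so this function does not change sign on $\overline\tau$. As $u\geq0$, it follows that $u^{(i)}\geq0$ whenever $t_i>0$. There are finitely many bases, and the claim follows.

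The module of the statement is spanned by the products of $x^u$ with the generator of degree $b_l$, placed in degree $t$, where $(u,t)\in\N^{m+r}$ and $Xu=b-b_l+\sum t_i\alpha_i$. For each $l$ these pairs, if there are any, are the integral points of a polyhedron with recession cone $K$. The generators of $K$ just found correspond to monomials in $R_0=\C$ or in one of the $R_{\alpha_i}$. We conclude by Gordan's lemma.
\end{proof}

The next lemma shows how divisibility is used. It provides two points with a common origin $b$, even when they stay close to different walls.

\begin{lemma}\label{normal}
Let $\gamma_\nu^+,\gamma_\nu^-$ be two sequences in $\Sigma$ with $\gamma_\nu^+-\gamma_\nu^-\in\nu!\,\Gamma$. There are topes $\tau^\pm\subset C(X)$, disjoint finite sets $I^\pm$, vectors $\alpha_i\in\overline{\tau^\pm}\cap\Gamma_X$ for $i\in I^\pm$, and $b\in\Gamma$ such that, along a subsequence,
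$$\gamma_\nu^\pm=b+2\sum_{i\in I^\pm}t_{i,\nu}\,\alpha_i ,$$
where the $t_{i,\nu}$ are integers which tend to $+\infty$ with $\nu$.
\end{lemma}
\begin{proof}
By (\ref{supp}), along a subsequence $\gamma_\nu^\pm$ stays in a fixed translate of the closure of a tope $\tau^\pm\subset C(X)$. Choose generators $\alpha_i\in\Gamma_X$ of $\overline{\tau^\pm}$. Taking integral parts of coefficients, we write $\gamma_\nu^\pm$ as a bounded element of $\Gamma$ plus a combination of the $2\alpha_i$ with coefficients $t_{i,\nu}\in\N$. Along a further subsequence the bounded element is constant, and each $t_{i,\nu}$ is constant or tends to infinity. Collecting the constant terms, we get
$$\gamma_\nu^\pm=c^\pm+2\sum_{i\in I^\pm}t_{i,\nu}\,\alpha_i,\qquad c^\pm\in\Gamma,\quad t_{i,\nu}\to\infty .$$
Consider the quotient of $\Gamma$ by the subgroup generated by the $2\alpha_i$, $i\in I^+\cup I^-$. The image of $c^+-c^-$ in it is divisible by $\nu!$ for infinitely many $\nu$. This quotient is a finitely generated abelian group, so the image is zero. Hence there are integers $s_i$ such that
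$$c^+-2\sum_{i\in I^+}s_i\alpha_i=c^--2\sum_{i\in I^-}s_i\alpha_i .$$
Call this vector $b$, and replace $t_{i,\nu}$ by $t_{i,\nu}+s_i$.
\end{proof}

\subsection{Midpoints and supports}

\begin{proposition}\label{mid}
Let $p>n$. There is $N\geq1$ such that, for all $\gamma\in\Gamma$ and $k\in N\Gamma$ with $\gamma\pm k\in\Sigma$,
\begin{equation}\label{midineq}
h_M(\gamma+k)^{1/p}+h_M(\gamma-k)^{1/p}\leq2\,h_M(\gamma)^{1/p}.
\end{equation}
\end{proposition}
\begin{proof}
Otherwise, for each $\nu$ there is a counterexample $\gamma_\nu,k_\nu$ with $k_\nu\in\nu!\,\Gamma$. Apply Lemma \ref{normal} to $\gamma_\nu^\pm:=\gamma_\nu\pm k_\nu$ and put $I:=I^+\cup I^-$. Along the subsequence we have $\gamma_\nu=b+\sum_{i\in I}t_{i,\nu}\alpha_i$.

Take indeterminates $T_i$, $i\in I$, and let $B\subset R[T]$ be the $\N^I$--graded algebra generated by the spaces $R_{\alpha_i}T_i$. It is a domain and these spaces are non zero. So $B$ is the multihomogeneous coordinate ring of a variety $Z$ in a product of projective spaces indexed by $I$. The function field of $Z$ is contained in the field of quotients of homogeneous elements of $R$ of equal degree. Any $d$ generators $x_l$ with linearly independent degrees are algebraically independent over that field. Therefore $\dim Z\leq\dim R-d=n<p$.

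Now consider the torsion free $B$--module
$$\bigoplus_{t\in\N^I}M_{b+\sum t_i\alpha_i}\,T^t\ \subset\ M[T].$$
Let $G$ be the submodule generated by the components for which $t$ is supported in $I^+$ or in $I^-$. By Lemma \ref{fg}, applied to $\tau^+$ and to $\tau^-$, the module $G$ is finitely generated. It is non zero because $\gamma_\nu^+\in\Sigma$. As $G$ has no torsion, the associated sheaf $\mathcal G$ on $Z$ has positive rank, and the natural map $G_t\to H^0(Z,\mathcal G(\sum t_iL_i))$ is injective for every $t$.

Take $\nu$ large, put $t:=(t_{i,\nu})_{i\in I}$ and define $D^\pm$ as in Theorem \ref{sections}. By construction $M_{\gamma_\nu^+}$ and $M_{\gamma_\nu^-}$ are components of $G$, so
$$h_M(\gamma_\nu^\pm)\leq h^0(\mathcal G(2D^\pm)).$$
The component $G_t$ is a subspace of $M_{\gamma_\nu}$, so by (C)
$$h_M(\gamma_\nu)\geq\dim G_t=h^0(\mathcal G(D^++D^-)).$$
Theorem \ref{sections} now shows that $\gamma_\nu,k_\nu$ satisfy (\ref{midineq}), a contradiction.
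\end{proof}

To treat more than two points we also need to know that $\Sigma$ has no holes on the cosets.

\begin{lemma}\label{holes}
There is $N\geq1$ such that, if $\gamma\in\Gamma$ lies in the convex hull of $\Sigma\cap(\gamma+N\Gamma)$, then $\gamma\in\Sigma$.
\end{lemma}
\begin{proof}
Otherwise, for each $\nu$ some $\gamma_\nu\in\Gamma\setminus\Sigma$ is a convex combination, with positive coefficients, of points of $\Sigma\cap(\gamma_\nu+\nu!\,\Gamma)$. Let $\delta_\nu$ be one of these points.

Define $C(X)$ by finitely many inequalities $\ell\geq0$, where the linear forms $\ell$ are integral on $\Gamma$. By (\ref{supp}) they are bounded below on $\Sigma$. So along a subsequence each $\ell(\gamma_\nu)$ is constant or tends to $+\infty$. Call $\ell$ {\it bounded} in the first case. Let $\underline r$ be the common kernel of the bounded forms, and let $X':=X\cap\underline r$. Then $C(X)\cap\underline r=C(X')$. For $\nu'$ fixed and $\nu$ large, the vector $\gamma_\nu-\gamma_{\nu'}$ lies in $\underline r$ and the remaining forms are positive on it. Hence $C(X')$ has interior points in $\underline r$, and $X'$ spans $\underline r$.

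Let $\ell$ be bounded and let $\delta$ run over the points of the convex combination giving $\gamma_\nu$. The numbers $\ell(\delta)-\ell(\gamma_\nu)$ are multiples of $\nu!$ and are bounded below independently of $\nu$. So they are non negative for large $\nu$. Their weighted mean is zero, so they vanish. Thus, for large $\nu$,
$$\gamma_\nu-\delta_\nu\in\nu!\,(\Gamma\cap\underline r)\subset\Z X'.$$

Using (\ref{supp}), write $\delta_\nu\in\beta_\nu+\N X'$, where $\beta_\nu\in\Sigma$ is the sum of some $b_l$ and of an element of $\N(X\setminus X')$. The sum of the bounded forms is positive on $X\setminus X'$, and its value at $\beta_\nu$ is eventually constant. Therefore $\beta_\nu$ takes finitely many values.

By Gordan's lemma there is $c\in\N X'$ such that $c+(\Z X'\cap C(X'))\subset\N X'$. For large $\nu$ the vector $\gamma_\nu-\beta_\nu-c$ lies in $\Z X'$, and the remaining forms are positive on it, so it lies in $C(X')$. Hence $\gamma_\nu\in\beta_\nu+\N X'\subset\Sigma$, a contradiction.
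\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $R$ be a finitely generated $\Gamma$--graded domain over $\C$ with $R_0=\C$, and let $M$ be a finitely generated, graded, torsion free $R$--module. For every real $p>n=\dim R-\dim\langle X\rangle$ there is an integer $N\geq1$ with the following property.

Let $\gamma,\gamma_0,\dots,\gamma_q\in\Gamma$ be congruent modulo $N\Gamma$, and let $\gamma=\sum_j\lambda_j\gamma_j$ with $\lambda_j>0$ and $\sum_j\lambda_j=1$. If all the $h_M(\gamma_j)$ are non zero, then
\begin{equation}\label{bm}
h_M(\gamma)^{1/p}\geq\sum_j\lambda_j\,h_M(\gamma_j)^{1/p}.
\end{equation}
In all cases
\begin{equation}\label{logc}
h_M(\gamma)\geq\prod_jh_M(\gamma_j)^{\lambda_j}.
\end{equation}
\end{theorem}
\begin{proof}
Inequality (\ref{logc}) is trivial if a factor vanishes. Otherwise it follows from (\ref{bm}) by comparing the arithmetic and geometric means. So we prove (\ref{bm}).

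Let $N_1$ satisfy both Proposition \ref{mid} and Lemma \ref{holes}, and set $N:=2dN_1$. Put $f:=h_M^{1/p}$. The systems of non negative weights which represent $\gamma$ as a convex combination of the $\gamma_j$ form a polytope. The right hand side of (\ref{bm}) is maximal at a vertex of this polytope, where the points with non zero weight are affinely independent. Thus we may assume that the $\gamma_j$ are the vertices of a simplex, and $q\leq d$.

Let $\Omega$ be the finite set of points of this simplex which lie in $\gamma+N_1\Gamma$. By Lemma \ref{holes}, $\Omega\subset\Sigma$. We claim that, if $\omega=\sum\mu_j\gamma_j\in\Omega$ is not a vertex, there is a non zero $k\in N_1\Gamma$ with $\omega\pm k\in\Omega$. If two barycentric coordinates $\mu_i,\mu_j$ are at least $1/(2d)$, take $k=(\gamma_i-\gamma_j)/(2d)$. If not, one coordinate $\mu_j$ is at least $1/2$, and we take $k=\omega-\gamma_j$.

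Let $\psi$ be the affine function on the simplex which agrees with $f$ at the vertices. Consider the points of $\Omega$ where $f-\psi$ is minimal, and let $\omega$ be an extreme point of their convex hull. If $\omega$ were not a vertex of the simplex, (\ref{midineq}) would force $f-\psi$ to be minimal at both points $\omega\pm k$, which is impossible. So the minimum is $0$, and $f(\gamma)\geq\psi(\gamma)$. This is (\ref{bm}).
\end{proof}

The passage from midpoints to simplices in this proof is the idea of Reznick's mediated sets \cite{Re}.

\begin{corollary}\label{part}
The conclusions of Theorem \ref{main} hold for the following functions.
\begin{enumerate}[i)]
\item The partition function $\mathcal P_X$ of any list of $m$ non zero vectors of $\Gamma$ generating a pointed cone of dimension $d$, with $p>m-d$.
\item The function $b\mapsto\#\{y\in\Z^n\,|\,\Lambda y\leq b\}$ on $\Z^m$, with $p>n$. Here $\Lambda$ is any integral $m\times n$ matrix such that $\Lambda y\leq0$ implies $y=0$.
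\end{enumerate}
\end{corollary}
\begin{proof}
For {\it i)} take the polynomial ring with variables of degrees $a_1,\dots,a_m$. For {\it ii)} take the algebra of the semigroup $\{(y,b)\in\Z^{n+m}\,|\,\Lambda y\leq b\}\simeq\Z^n\times\N^m$, graded by $b$.
\end{proof}

Part {\it ii)} should be compared with the Brunn--Minkowski inequalities for integral points of \cite{INZ} and \cite{HKS}. These apply to arbitrary sets, but enlarge the middle set by a cube.

\begin{example}
Let $\Gamma=\Z$ and $X=[1,2,3]$, so that $n=2$. The values of $\mathcal P_X$ at $0,1,2$ are $1,1,2$, so (\ref{logc}) fails for $N=1$. Moreover $\mathcal P_X(6j)=3j^2+3j+1$ for $j\geq0$, and the square root of this polynomial is strictly convex. So for $p=n$ no value of $N$ gives (\ref{bm}).
\end{example}

\begin{example}
Let $R=\C[x_1,x_2]$ with its $\Z^2$--grading, and $M=R\oplus R/(x_1)$. Then $h_M$ equals $2$ on one edge of the quadrant and $1$ on the rest of it. It is not log--concave on any $N\Gamma$. So the hypothesis on torsion is needed, and piecewise quasi--polynomiality together with a concave leading term is not enough.
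\end{example}

\section{Multiplicities}\label{mult}

\subsection{Okounkov's conjecture}
From now on $G$ is a connected complex reductive group, $U$ is a maximal unipotent subgroup and $\Gamma_G$ is the character lattice of a maximal torus normalizing $U$. We denote by $V_\lambda$ the irreducible module of highest weight $\lambda$, and set $V_\lambda=0$ if $\lambda$ is not dominant.

\begin{theorem}\label{gmult}
Let $G$ act rationally, by graded automorphisms, on a finitely generated $\Gamma$--graded domain $R$ with $R_0=\C$. The multiplicity
$$(\gamma,\lambda)\longmapsto\dim\operatorname{Hom}_G(V_\lambda,R_\gamma)$$
satisfies (\ref{logc}) on each coset of $N(\Gamma\times\Gamma_G)$, for some $N\geq1$.
\end{theorem}
\begin{proof}
The algebra $R^U$ is a domain, graded by $\Gamma\times\Gamma_G$. It is finitely generated by the theorem of Had\v ziev and Grosshans \cite[\S9]{Gro}. Its Hilbert function is the multiplicity in the statement, so Theorem \ref{main} applies.
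\end{proof}

For the ring of sections of an ample $G$--line bundle on a projective variety, this is the exact form of the asymptotic theorem of \cite{O1}.

\begin{corollary}\label{branch}
Let $G\to\hat G$ be a homomorphism of connected reductive groups. There is $N\geq1$ such that the multiplicity of $V_\lambda$ in the irreducible $\hat G$--module $V_{\hat\lambda}$ is a log--concave function of $(\hat\lambda,\lambda)$, in the sense of (\ref{logc}), on each coset of $N(\Gamma_{\hat G}\times\Gamma_G)$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{gmult} to the finitely generated domain $\C[\hat G/\hat U]\simeq\bigoplus_{\hat\lambda}V_{\hat\lambda}$, where $\hat U$ is a maximal unipotent subgroup of $\hat G$.
\end{proof}

For the diagonal $G\to G\times G$ we obtain the tensor product multiplicities $c_{\lambda,\mu}^\nu$. In particular, for some $N$ depending only on $G$, the function
$$(\lambda,\mu,\nu)\longmapsto\log c_{N\lambda,N\mu}^{N\nu}$$
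is concave. For general linear groups and $N=1$ this statement is Conjecture 1 of \cite{O2}. It was observed in \cite{CDW} that the inequality holds eventually along each ray, with a threshold depending on the ray.

The inclusion of a maximal torus gives the weight multiplicities, jointly in the highest weight and the weight. The map $GL_a\times GL_b\to GL_{ab}$ gives the Kronecker coefficients with bounded numbers of rows. The map $G\to GL(V_\mu)$ gives the plethysm coefficients with fixed inner module $V_\mu$.

\begin{remark}
The factor $N$ must depend on the rank. Let $\nu=(4^r,3^{2r},2^r)$ and $\mu=(3^r,2^r,1^r)$. By the computations of \cite[\S\S3--4]{CDW}, $c_{N\mu,N\mu}^{N\nu}$ is a polynomial in $r$ of degree $1+N^2$. Since $1+4N^2>2(1+N^2)$, log--concavity at the stretching factors $0,N,2N$ fails for large $r$.
\end{remark}

\subsection{An equivariant form}
Since Theorem \ref{main} holds for all domains and on all cosets, it also yields inclusions of representations.

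\begin{theorem}\label{equiv}
Let $G$ and $R$ be as in Theorem \ref{gmult}, and let $q\geq2$. There is $N\geq1$ with the following property. Let $\gamma_1,\dots,\gamma_q,\delta_1,\dots,\delta_q\in\Gamma$ be congruent modulo $N\Gamma$, and suppose that $\delta_i=\sum_jp_{ij}\gamma_j$ for a doubly stochastic matrix $(p_{ij})$. Then there is an injection of $G$--modules
$$R_{\gamma_1}\otimes\cdots\otimes R_{\gamma_q}\ \hookrightarrow\ R_{\delta_1}\otimes\cdots\otimes R_{\delta_q}.$$
\end{theorem}
\begin{proof}
The algebra $R^{\otimes q}$ is a finitely generated domain graded by $\Gamma^q$, on which $G$ acts diagonally. Take $N$ from Theorem \ref{gmult} for this algebra. Fix $\lambda$. The multiplicity of $V_\lambda$ is a function on $\Gamma^q$ which is invariant under permutations of the factors. By Birkhoff's theorem, $(\delta_1,\dots,\delta_q)$ is a convex combination of the permutations of $(\gamma_1,\dots,\gamma_q)$, and all these points are congruent modulo $N\Gamma^q$. By (\ref{logc}), the multiplicity of $V_\lambda$ on the right is at least its multiplicity on the left.
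\end{proof}

Taking $R=\bigoplus_\lambda V_\lambda$ and $q=2$, we get the following.

\begin{corollary}
For every connected reductive group $G$ there is $N\geq1$ such that, whenever $\lambda,\mu\in\Gamma_G$ and $\lambda\pm N\mu$ are dominant,
$$V_{\lambda+N\mu}\otimes V_{\lambda-N\mu}\ \hookrightarrow\ V_\lambda\otimes V_\lambda .$$
\end{corollary}

For general linear groups this holds with $N=1$. That case was conjectured by Okounkov and proved by Lam, Postnikov and Pylyavskyy \cite{LPP}.

\end{document}
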